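\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\RP}{\mathbb R^+}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fe}{\mathfrak e}
\newcommand{\MO}{\mathcal O}
\newcommand{\ME}{\mathcal E}
\newcommand{\MH}{\mathcal H}
\newcommand{\MK}{\mathcal K}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sm}{\mathsf m}
\newcommand{\hE}{\widehat E}
\newcommand{\HW}{\mathrm{HW}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\we}{\wedge}
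\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Compactness for the Haydys--Witten equations]{A priori estimates and compactness for the Haydys--Witten equations with knot singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an a priori estimate for solutions of the five-dimensional Haydys--Witten equations on $\RR^4\times\RP$ with a Nahm pole at the boundary and a knot singularity along an arbitrary link cobordism. It holds for every compact semisimple group and all weights, and requires only a bound on the topological energy. Sequences of solutions with bounded energy therefore subconverge smoothly in the interior: the Higgs field cannot diverge and instantons cannot bubble off. For $\mathrm{SO}(3)$ and weight one, the case related to Khovanov homology, the limit keeps the knot singularity, in the sense of convergence in measure.
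\end{abstract}

\maketitle

\section{Introduction}
Witten's gauge-theoretic approach to knot invariants \cite{Witten} has two layers. In the first, the Jones polynomial of a link $K\subset\RR^3$ is conjectured to count solutions of the Kapustin--Witten (KW) equations on $\RR^3\times\RP$ which have a Nahm pole at the boundary and a further singularity along $K$. In the second, these solutions generate a Floer complex whose homology should be Khovanov homology. The differential, and the maps induced by link cobordisms, count solutions of the five-dimensional equations of Haydys \cite{Haydys} and Witten on $\RR^4\times\RP$. These solutions are singular along a surface $S$ in the boundary.

Such counts require compactness, and this can fail in three ways. The Higgs field may diverge, as in \cite{TaubesSL2}. Curvature may concentrate along curves, as in \cite{Tian}. Finally, the singularity along $S$ may change in the limit. Moreover, the usual starting point of a compactness proof is missing, because the energy near $S$ is infinite even after the Nahm pole has been subtracted.

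Most earlier work concerns the four-dimensional equations. Mazzeo and Witten \cite{MW1,MW2} developed the linear and regularity theory. In the absence of knots, Leung and Takahashi \cite{LT} proved an energy bound on $S^3\times\RP$, and Taubes \cite{TaubesNP} proved compactness for $\mathrm{SU}(2)$ over $3$-manifolds of positive Ricci curvature. He and Mazzeo \cite{HM} studied $S^1\times\Sigma\times\RP$ with knots parallel to the circle factor, where a Weitzenb\"ock identity reduces the equations to three dimensions. Bleher \cite{Bleher1} gave a related decoupling argument in five dimensions. His survey \cite{Bleher2} names compactness and gluing as the main missing parts of the Floer theory. We know of no published a priori estimate for the five-dimensional problem with knots.

We now state our results. Let $G$ be compact, connected and semisimple. A \emph{link cobordism} is an oriented, properly embedded surface $S\subset\RR_t\times\RR^3_{x'}$ which is compact over $|t|\le T$ and equals the product of a half-line with a link, possibly empty, over $t\ge T$ and over $t\le -T$. Each component carries a weight. Let $R$ be the distance to $S\times\{0\}$ in $M=\RR^4\times\RP_y$. The fields are a connection $A$ with curvature $F$ and a triple $\phi=(\phi_1,\phi_2,\phi_3)$ of adjoint-valued functions. Put
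\begin{equation}\label{E}
E=|F|^2+|\na_x\phi|^2+|N|^2,\qquad N_1=\na_y\phi_1+[\phi_2,\phi_3]\ \text{ and cyclically},
\end{equation}
where $\na_x$ is the covariant derivative along $\RR^4$. Let $Z$ be the energy density in the two directions tangent to $S$, and let $\delta$ be the pointwise distance from $\phi$ to the gauge orbit of the Nahm pole.

Nahm pole solutions are defined in Definition \ref{def}, and their topological energy $\ME$ in \eqref{top}. If $S=\RR\times K$, then $\ME$ is the usual Floer energy $\int|\iota_{\pa_t}F|^2+|\na_t\phi|^2$.

\begin{theorem}\label{thmA}
Fix $G$, a weighted link cobordism $S$, and $\Lambda\ge0$. There are constants $r_0$, $C$ and $C_\ell$ such that every Nahm pole solution with $\ME\le\Lambda$ satisfies the following, for all $t_0\in\RR$, $0<r\le 1$ and $\ell\geq 1$:
\begin{itemize}
\item[i)] $\displaystyle\int_{|t-t_0|<1,\ R>r}E\le C/r$;
\item[ii)] $\displaystyle\int_{|t-t_0|<1,\ |x'|+y<\ell}\delta^2\le C_\ell$;
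\item[iii)] $\displaystyle\int_{|t-t_0|<1,\ R<r_0/2}Z\le C$.
\end{itemize}
\end{theorem}
The rate $1/r$ in i) is that of the model singularity, so it cannot be improved.

\begin{theorem}\label{thmB}
For Nahm pole solutions with $\ME\le\Lambda$, the fields $\phi$ and $F$ and all their covariant derivatives are bounded on $\{|x'|<\ell,\ \ell^{-1}<y<\ell\}$ by constants independent of the solution. Every sequence of such solutions has a subsequence which converges, after gauge transformations, in $C^\infty_{\mathrm{loc}}(M)$. The limit solves the equations and satisfies i)--iii).
\end{theorem}

For weights larger than one, Taubes' solutions \cite{TaubesInst} show that the weight can drop in a limit. This does not happen for the weight relevant to Khovanov homology. Let $\delta_0$ be the pointwise distance from $\phi$ to the gauge orbit of the model singularity along $S$.

\begin{theorem}\label{thmC}
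Let $G=\mathrm{SO}(3)$ and let all weights equal one. For each $\ep>0$ there is $r_\ep>0$ such that every Nahm pole solution with $\ME\le\Lambda$ satisfies
\[
\mathrm{vol}\,\{\,|t-t_0|<1,\ r/2<R<r,\ R\,\delta_0>\ep\,\}\le\ep r^3\qquad\text{for all } t_0\in\RR,\ r<r_\ep .
\]
The same holds for every limit in Theorem \ref{thmB}.
\end{theorem}

\begin{corollary}\label{corD}
\begin{itemize}
\item[i)] Let $S=\RR\times K$. Any sequence of translates of Floer trajectories with energy at most $\Lambda$ subconverges in $C^\infty_{\mathrm{loc}}(M)$ to a solution of energy at most $\Lambda$. The limit is subsequentially asymptotic to KW solutions as $t\to\pm\infty$.
\item[ii)] Let $S$ be closed. Every Nahm pole solution with $\int_{R>1}\big(E+\delta^2/(1+|x|^2+y^2)\big)<\infty$ has $\ME=0$. For these solutions the three theorems hold with no energy hypothesis.
\end{itemize}
\end{corollary}

\begin{remark}
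These results do not yet construct the Floer homology. The limits satisfy the boundary conditions in the integral forms stated above. We do not prove that they have the pointwise asymptotics of Definition \ref{def}, nor that no energy is lost at $y=0$ or at spatial infinity. We do not discuss existence, transversality or gluing.
\end{remark}

The proof of Theorem \ref{thmA} plays two estimates against each other. A Weitzenb\"ock identity bounds the energy outside a tube around $S$ by a flux through the boundary of the tube. A monotonicity formula bounds the energy on small shells around $S$ by the density of the model singularity, plus the energy at one fixed scale. The formula is in the spirit of \cite{Price,Weiss}, but its density \emph{decreases} with the scale, so the boundary condition at $S$ provides an upper bound. The positivity it needs comes from a sharp inequality for the principal $\mathfrak{su}(2)$, proved in Section \ref{sec:alg}.

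The use of $N$ in \eqref{E} is due to \cite{MW1}. The identity for the tangential energy extends those of \cite{MW2,HM,Bleher1} to curved surfaces, and its hyperk\"ahler form is suggested by \cite{Haydys2}.

\section{The Haydys--Witten Equations and the Nahm Pole Boundary Conditions}
\subsection{The Haydys--Witten Equations}
Write $x=(x_0,\dots,x_3)=(t,x')$, with coordinate vectors $e_\mu$. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. Define complex structures on $\RR^4$ by $J_ke_0=e_k$ and $J_ke_i=e_j$, so that $J_1J_2=J_3$. Fix an invariant inner product on the Lie algebra $\g$, and set
\[
\phi^\times_k=[\phi_i,\phi_j],\qquad N=\na_y\phi+\phi^\times,\qquad F^+_k=F(e_0,e_k)+F(e_i,e_j),\qquad F_y=\iota_{\pa_y}F .
\]
The Haydys--Witten equations for $u=(A,\phi)$ state that $\HW(u)=(\sa,\sbb)$ vanishes, where
\begin{equation}\label{HW}
\sa_k=N_k-F_k^+,\qquad \sbb(v)=F_y(v)-\sum_k\na_{J_kv}\phi_k\quad(v\in\RR^4).
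\end{equation}
We shall often use the second expression in the form
\begin{equation}\label{Fueter}
\sbb(J_kv)=F_y(J_kv)+\na_v\phi_k+\na_{J_jv}\phi_i-\na_{J_iv}\phi_j .
\end{equation}
For $v\in\RR^4$ put $Q(v)=|\iota_vF|^2+|\na_v\phi|^2$. Solutions with $Q(e_0)\equiv 0$ are the solutions of the KW equations on $\RR^3\times\RP$ with $\phi_y=0$.

A change of oriented orthonormal frame rotates the triple $(J_k)$, and the equations are unchanged if $(\phi_k)$ is rotated with it. At a point near $S$, we call a frame \emph{adapted} if $e_0,e_1$ span the tangent plane at the nearest point of $S$. In an adapted frame,
\[
Z=Q(e_0)+Q(e_1).
\]

\subsection{The Model Solutions}
Let $\ft=(\ft_1,\ft_2,\ft_3)$ be a principal triple, with $\ft^\times=\ft$. The principal triples form a single adjoint orbit $\MO$ \cite{Kostant}. The Nahm pole is the solution $A=0$, $\phi=\ft/y$, and $\delta=\dist(\phi,y^{-1}\MO)$.

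Fix $r_1\le1$ smaller than the normal injectivity radius of $S$. The region $R<r_1$ is fibred over $S$ by three-dimensional half-balls. On these we use an adapted frame and coordinates $x_2+ix_3=R\cos s\,e^{i\theta}$, $y=R\sin s$.

Witten \cite{Witten} and Mikhaylov \cite{Mikhaylov} attach to each weight a model solution on the normal half-space. It is invariant under dilations and, up to gauge, under rotations. Near $s=0$ it has the form $y\phi=\ft+O(s^2)$, $A=O(s^2)\,d\theta$. For $\mathrm{SO}(3)$ we normalize $|\ft_i|=1$. With $n=k+1$ and $\tanh\vartheta=\sin s$, the model of weight $k$ is then given off the axis by
\begin{equation}\label{model}
R\phi=(f\ft_1,g\ft_2,g\ft_3),\quad A=(f\sin s-1)\,\ft_1\,d\theta,\qquad f=n\coth n\vartheta,\quad g=\frac{n\cosh\vartheta}{\sinh n\vartheta}.
\end{equation}

As in \cite{MW2}, we place the model on each half-ball to obtain a reference pair $u_0=(A_0,\phi_0)$. We choose the components of $A_0$ along $S$ smooth, homogeneous of degree zero, and independent of $t$ on the ends. Near $s=0$ we choose them so that the Cartesian components of the leading coefficient $\ft$ are parallel. Differentiation along $S$ costs no power of $R$, and the model solves the part of the equations normal to $S$. Hence $u_0$ satisfies
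\begin{equation}\label{ref}
y|\phi_0|\le C,\qquad \sqrt E+\delta/R\le CR^{-2},\qquad \sqrt Z+|\HW|\le CR^{-1}.
\end{equation}
Theorems \ref{thmA} and \ref{thmB} use only these bounds on $u_0$. In Theorem \ref{thmC}, $\delta_0=\min_{g\in G}|\phi-\mathrm{Ad}_g\phi_0|$.

\subsection{The Boundary Conditions}
\begin{definition}\label{def}
A smooth solution $u$ of the Haydys--Witten equations on $M$ is a \textbf{Nahm pole solution} if:
\begin{itemize}
\item[i)] $E\to0$ and $\delta\to0$ as $y\to0$, locally uniformly on $\RR^4\setminus S$;
\item[ii)] on some tube $R<r_u$ there is a gauge in which $u=u_0+\tilde u$, where
\[
y^{-1}|\tilde u|+|\na^{A_0}\tilde u|\le C_u\,R^{-1}y^{-\nu}\qquad\text{for some }\nu\in(0,\tfrac12);
\]
\item[iii)] $y|\phi|$ is bounded, and for each $r>0$,
\[
\sup_{t_0}\int_{|t-t_0|<1,\ R>r}\Big(E+\frac{\delta^2}{1+|x'|^2+y^2}\Big)<\infty .
\]
\end{itemize}
\end{definition}

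All constants in this definition may depend on $u$. Conditions i) and ii) are modelled on the estimates that regularity theory gives in the stationary case \cite{MW1,MW2}, \cite[Section 2.2]{HM}. In five dimensions we take them as the definition. The restriction $\nu<\frac12$ makes $\na\tilde u$ locally square integrable. Condition iii) says that $u$ approaches the Nahm pole at spatial infinity in the finite energy sense.

Constants written $C$, or implicit in $O(\cdot)$, never depend on the solution unless they carry a subscript $u$. We fix $t_0$ and use the weight
\[
\eta=\operatorname{sech}t+\operatorname{sech}(t-t_0).
\]
Then $|\eta'|\le\eta\le2$ and $\int_S\eta\le C$, and no constant depends on $t_0$. We also fix cutoffs $w_r=w(R/r)$, where $w$ increases from $0$ on $[0,\frac12]$ to $1$ on $[1,\infty)$.

\section{An Inequality for the Principal Embedding}\label{sec:alg}
For $\phi\in\g^3$ let $W=\la\phi_1,[\phi_2,\phi_3]\ra$, whose gradient is $\phi^\times$. For $y>0$ define
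\begin{equation}\label{VU}
\begin{gathered}
V=\tfrac12|\phi|^2-yW-\tfrac12y^{-2}|\ft_1|^2,\qquad \rho=\phi-y\phi^\times,\\
U=|\rho|^2-2V=y^2|\phi^\times|^2-4yW+y^{-2}|\ft_1|^2 .
\end{gathered}
\end{equation}
Thus $\rho$ is the gradient of $V$ in $\phi$, and $y^2V$ is a function of $\psi=y\phi$ alone. Up to a constant, it is the function whose gradient flow is studied in \cite{Kronheimer}. All three quantities vanish at the Nahm pole.

The next lemma says that the irreducible ``fuzzy sphere'' minimizes the potential of \cite{Myers}. This is often asserted in the physics literature. We give a proof for all $\g$.

\begin{lemma}\label{iso}
We have $U\ge0$.
\end{lemma}
\begin{proof}
By scaling take $y=1$. Conjugate $\phi_1$ into the closed positive chamber of a Cartan subalgebra $\mathfrak h$. Let $\alpha_a$ be the simple roots, $\varpi_a$ the fundamental coweights, and $g_a=\alpha_a(\phi_1)\ge0$. Recall that $\la\varpi_a,\varpi_b\ra\ge0$ and that $\ft_1$ is conjugate to $\sum\varpi_a$.

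On the real root plane of a positive root $\alpha=\sum n_a(\alpha)\alpha_a$, an element $h\in\mathfrak h$ acts as $\alpha(h)I$, where $I$ is a rotation by a right angle. Put $c_\alpha=\la I\phi_2^\alpha,\phi_3^\alpha\ra$ and $\Phi_a=\sum_\alpha n_a(\alpha)c_\alpha$. The $\mathfrak h$-component $\mu$ of $[\phi_2,\phi_3]$ satisfies $\la\mu,h\ra=\sum c_\alpha\alpha(h)$. Hence $\la\mu,\varpi_a\ra=\Phi_a$ and $W=\sum\Phi_ag_a$.

Since $2|c_\alpha|\le|\phi_2^\alpha|^2+|\phi_3^\alpha|^2$ and $\alpha(\phi_1)^2\ge\sum n_a(\alpha)g_a^2$,
\[
|[\phi_1,\phi_2]|^2+|[\phi_1,\phi_3]|^2\ge2\sum_a|\Phi_a|g_a^2 .
\]
Let $\varpi$ be the sum of those $\varpi_a$ with $\Phi_a>0$, so that $|\varpi|\le|\ft_1|$. Minimizing over $g_a\ge0$ gives
\[
U\ge|\mu|^2+\sum_a\big(2|\Phi_a|g_a^2-4\Phi_ag_a\big)+|\ft_1|^2\ge|\mu|^2-2\la\mu,\varpi\ra+|\ft_1|^2\ge0 .\qedhere
\]
\end{proof}

We measure the deviation from the Nahm pole by $D=(|\rho|^2+U)^{1/2}$. Note that $2|V|\le D^2$.

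\begin{lemma}\label{Dlemma}
We have $\delta\le CD$ and $|V|\le C\delta D$. Where $y|\phi|\le \ell$, also $D\le C_\ell\,\delta$.
\end{lemma}
\begin{proof}
Take $y=1$. Since $V$ and $\rho$ vanish on $\MO$, we have $|\rho|\le C\delta$ and $|V|\le C\delta^2$ on bounded sets. This gives the last claim.

Next, $3W=|\phi|^2-\la\phi,\rho\ra$, so
\begin{equation}\label{Vform}
V=\tfrac16|\phi|^2+\tfrac13\la\phi,\rho\ra-\tfrac12|\ft_1|^2 .
\end{equation}
Together with $2V\le|\rho|^2$, this yields $|\phi|\le C(1+|\rho|)$. The first two claims follow for large $\phi$.

If $D=0$, then $\phi$ is an $\mathfrak{su}(2)$ triple with $|\phi_1|=|\ft_1|$. By Dynkin's theorem its numbers $g_a$ lie in $\{0,\frac12,1\}$. They must all equal $1$, so $\phi\in\MO$. The kernel of the Hessian of $V$ at $\ft$ consists of the $1$-cocycles of $\mathfrak{su}(2)$ with values in $\g$. By Whitehead's lemma these are tangent to $\MO$. Hence $|\rho|\ge c\,\delta$ near $\MO$, and compactness gives the claims on bounded sets.
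\end{proof}

For a pair $(A,\phi)$, write
\[
\psi'=\na_y(y\phi)=\rho+yN,\qquad \Gamma=D+y\sqrt E,\qquad \hE=E+D^2/R^2 .
\]
Then $|\rho|,|\psi'|\le\Gamma\le2R\hE^{1/2}$. The following Hardy inequality is the only place where an undifferentiated bound on $\phi$ is extracted from the behaviour at infinity.

\begin{lemma}\label{hardy}
For $0<2r<\ell$, every Nahm pole solution satisfies
\[
\int_{R>2r,\ |x'|+y<\ell}\eta D^2\le C_{r,\ell}\int_{R>r}\eta E .
\]
\end{lemma}
\begin{proof}
The function $\delta$ is gauge invariant and $1$-Lipschitz in $\phi$. For almost every $(t,y)$ with $y>r$, Definition \ref{def} iii) lets us apply Hardy's inequality on $\RR^3$:
\[
\int\delta^2|x'|^{-2}dx'\le4\int|\na_x\phi|^2dx' .
\]

Since $\pa_y(yV)=\la\rho,\psi'\ra-V$, we have $y^2|N|^2=|\psi'|^2+U-2\pa_y(yV)$. Therefore
\[
D^2\le2|\psi'|^2+2y^2|N|^2+U\le4y^2|N|^2+4\pa_y(yV).
\]
Multiply by the square of a cutoff $\zeta(y)$, integrate along a vertical line, and use $|V|\le C\delta D$. This gives
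\[
\int\zeta^2D^2\,dy\le C\int y^2\big(\zeta^2|N|^2+\zeta'^2\delta^2\big)dy .
\]
If $\dist(x,S)\ge r$, take $\zeta=1$ on $[0,\ell]$ and $\zeta=0$ beyond $2\ell$. The boundary term at $y=0$ vanishes by Definition \ref{def} i). If $\dist(x,S)<r$, let $\zeta$ also vanish on $[0,r]$ and equal $1$ on $[\sqrt3r,\ell]$. In both cases $\zeta'$ is supported in $[r,2\ell]$, where $\delta$ has already been estimated.
\end{proof}

\section{Weitzenb\"ock Identities for the Haydys--Witten Equations}
\subsection{The Pointwise Identity}
In this subsection $(A,\phi)$ is arbitrary, and differential forms are restricted to the slices $\RR^4\times\{y\}$. Put $\fp=\sum_k\la F(e_0,e_k),F(e_i,e_j)\ra$, so that $\la F\we F\ra=2\fp\,\mathrm{vol}$. Define
\begin{align*}
\Omega_k&=\la F_y\we\na\phi_k\ra-\la\na\phi_i\we\na\phi_j\ra+\la N_k,F\ra,\\
\alpha_k&=\la\rho_k,F_y\ra+\la\psi_i',\na\phi_j\ra-\la\psi'_j,\na\phi_i\ra,\\
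\beta_k&=\la\rho_k,F\ra+y\la\na\phi_i\we\na\phi_j\ra .
\end{align*}
For a symmetric tensor $h$ on $\RR^4$, define $\Omega(h)$ by linearity from $\Omega(v\otimes v)=\sum_k\Omega_k(v,J_kv)$. Define $\beta(h)$ in the same way.

\begin{lemma}\label{point}
The following identities hold.
\begin{itemize}
\item[i)] $\Omega(v\otimes v)=Q(v)+\fp+O(|\HW|\,Q(v)^{1/2})$ for every unit vector $v$.
\item[ii)] $|\HW|^2=E+2\fp-\Omega(\mathrm{Id})$.
\item[iii)] $\Omega_k=\pa_y\beta_k-d\alpha_k$.
\item[iv)] $\fp\,\mathrm{vol}=\pa_y(y\fp)\,\mathrm{vol}-y\,d\la F_y\we F\ra$.
\end{itemize}
\end{lemma}
\begin{proof}
For i) we may take $v=e_0$. By \eqref{HW} and \eqref{Fueter},
\begin{align*}
\Omega(e_0\otimes e_0)={}&\la F_y(e_0),F_y(e_0)-\sbb(e_0)\ra+\sum_k\la\na_0\phi_k,\na_0\phi_k-\sbb(e_k)\ra\\
&+\sum_k\la F_k^++\sa_k,F(e_0,e_k)\ra .
\end{align*}
This is i). Identity ii) follows by expanding $|\sa|^2+|\sbb|^2$ and using $J_iJ_j=J_k$.

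For iii), use the Bianchi identity $\na_yF=d_AF_y$ and the relation $y\na_y\na\phi=\na(\psi'-\phi)+y[F_y,\phi]$. With $X=\la\na\psi_i'\we\na\phi_j\ra+\la\na\phi_i\we\na\psi_j'\ra+\la\rho_k,d_AF_y\ra$, we find
\begin{align*}
\pa_y\beta_k&=X+\la\na_y\rho_k,F\ra-\la\na\phi_i\we\na\phi_j\ra+y\la F_y\we\na\phi_k^\times\ra,\\
d\alpha_k&=X-\la F_y\we\na\rho_k\ra-\la F,[\psi_i',\phi_j]+[\phi_i,\psi_j']\ra .
\end{align*}
Subtract, and note that $\rho+y\phi^\times=\phi$ and $\na_y\rho_k+[\psi_i',\phi_j]+[\phi_i,\psi_j']=N_k$.

Finally, iv) follows from $\pa_y\la F\we F\ra=2d\la F_y\we F\ra$.
\end{proof}

The primitives in iii) are quadratic in the deviation from the Nahm pole. For unit vectors $v,v'$,
\begin{equation}\label{quad}
|\alpha_k(v)|+|\beta_k(v,v')|\le C\,\Gamma\,Q(v)^{1/2}.
\end{equation}
In particular, no boundary terms arise at $y=0$ below.

Set $\tau(v)=\sum_k\alpha_k(J_kv)$, and define $\Theta(v';h)$ by linearity in $h$ from
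\[
\Theta(v';v\otimes v)=\la v',v\ra\tau(v)-\sum_k\la v',J_kv\ra\alpha_k(v).
\]
Let $h$ be a field of symmetric tensors with compact support in $\overline M\setminus S$. Lemma \ref{point} iii) gives
\begin{equation}\label{weitz}
\int_M\Omega(h)=\int_M\Big(\sum_\mu\Theta(e_\mu;\pa_\mu h)-\beta(\pa_yh)\Big).
\end{equation}

\begin{lemma}\label{tau}
On $R<r_1$, for every unit vector $v\in\RR^4$,
\[
\tau(v)=-\pa_vV+O\big(\Gamma(\sqrt Z+|\HW|)\big).
\]
\end{lemma}
\begin{proof}
Use an adapted frame and put $c_k=\na_{J_jv}\phi_i-\na_{J_iv}\phi_j$. By \eqref{Fueter},
\[
\tau(v)=\sum_k\la\rho_k,\sbb(J_kv)-\na_v\phi_k\ra+y\sum_k\la N_k,c_k\ra ,
\]
and $\la\rho,\na_v\phi\ra=\pa_vV$. Every term of $F_2^+$ and $F_3^+$ has a tangential index, so $N_2,N_3=O(\sqrt Z+|\HW|)$.

It remains to bound $c_1$. If $v$ is normal to $S$, then $J_2v$ and $J_3v$ are tangent, so $c_1=O(\sqrt Z)$. If $v$ is tangent, so is $J_1v$, and $c_1=\sbb(J_1v)-F_y(J_1v)-\na_v\phi_1=O(\sqrt Z+|\HW|)$.
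\end{proof}

\subsection{The Topological Energy}
Return to the Cartesian frame. On a solution, Lemma \ref{point} gives $Q(e_0)=\dv\Xi$, where
\[
\Xi^y=\beta(e_0\otimes e_0)-y\fp,\qquad \Xi^\mu=-\Theta(e_\mu;e_0\otimes e_0)+y\,\zeta^\mu,\qquad \iota_\zeta\mathrm{vol}=\la F_y\we F\ra .
\]
We have $|\Xi|\le C\Gamma\sqrt E$. Near the cylindrical part of $S$ the vector $e_0$ is tangent to $S$, and Lemma \ref{tau} gives $|\Xi^0|\le C\Gamma\sqrt Z$ there.

Fix a compactly supported function $\gamma(t)$, with values in $[0,1]$, equal to $1$ on $[-T-1,T+1]$. If $S$ is a cylinder, take $\gamma=0$ instead. For $r\le r_1$ put $b_r=1-\gamma(1-w_r)$, and define
\begin{equation}\label{top}
\ME(u)=\int_M\big(b_r\,Q(e_0)+\na b_r\cdot\Xi\big)\in(-\infty,\infty].
\end{equation}
The second term is integrable by Definition \ref{def}. The value does not depend on $r$, because $b_r-b_{r'}$ has compact support in $\overline M\setminus S$. The integrand is $\dv(b_r\Xi)$. Thus $\ME$ plays the role of the change in the Floer action $\int_{\RR^3\times\RP}\Xi^0$ between the two ends, although we shall not use this interpretation.

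\subsection{The Estimate Away from $S$}
\begin{proposition}\label{outer}
If $u$ is a Nahm pole solution with $\ME\le\Lambda$, then for $r\le r_1$,
\[
\int_{R>r}\eta E\le C\Lambda+\frac Cr\int_{r/2<R<r}\eta\,\Gamma\sqrt E+C\int_{R<r}\eta\,\Gamma\sqrt Z .
\]
\end{proposition}
\begin{proof}
Apply \eqref{weitz} to $h=fh_0$, where $f\geq0$ and $h_0=\sum_ke_k\otimes e_k-e_0\otimes e_0$. We have
\[
\Theta(e_0;h_0)=\sum_k\alpha_k(e_k)-\tau(e_0)=0,
\]
so $\pa_tf$ does not appear. Let $\na'$ be the gradient in $(x',y)$. Then
\[
\int f\Big(\sum_kQ(e_k)-Q(e_0)+2\fp\Big)\le C\int|\na'f|\,\Gamma\sqrt E .
\]
On a solution $E\le2\sum_\mu Q(e_\mu)$, and $|\fp|\le (Q(e_0)E)^{1/2}$. Hence
\[
\int fE\le C\int fQ(e_0)+C\int|\na'f|\,\Gamma\sqrt E .
\]

We may take $f=\eta w_r$. Indeed, cutting off in $t$ costs nothing. Cutting off at $|(x',y)|\sim\ell$ costs at most $C\int_{|(x',y)|\sim\ell}\eta(E+D^2/\ell^2)$, which tends to $0$ by Definition \ref{def} iii).

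Finally $\eta w_r\le2b_r$, and $\int b_rQ(e_0)=\ME-\int\na b_r\cdot\Xi$. Here $\na b_r=\gamma\na w_r-\gamma'(1-w_r)\,dt$, and $\eta\ge c>0$ on the support of $\gamma$. The two bounds on $\Xi$ finish the proof.
\end{proof}

\subsection{The Tangential Energy}
\begin{proposition}\label{tang}
Every Nahm pole solution satisfies, for $r\le r_1$,
\[
\int_{R<r/2}\eta Z\le C+C\int_{r/2<R<r}\eta\hE+C\int_{R<r}\eta R^2\hE .
\]
\end{proposition}
\begin{proof}
\emph{Step 1.} We first consider a pair which obeys the bounds of Definition \ref{def} ii) but need not be a solution. Let $P$ be the orthogonal projection onto the tangent plane at the nearest point of $S$. Let $f\ge0$ have compact support in $\{0<R\le r_1\}$. By Lemma \ref{point} i),
\[
\int fZ=\int\Omega(fP)-2\int f\fp+O\Big(\int f|\HW|\sqrt Z\Big).
\]
Every monomial of $\fp$ and of $\la F_y\we F\ra$ has a factor with a tangential index. Thus Lemma \ref{point} iv) gives $|\int f\fp|\le C\int|\na f|\Gamma\sqrt Z$. By \eqref{quad} and Lemma \ref{tau}, the terms of \eqref{weitz} in which $f$ is differentiated are $O(|\na f|\Gamma(\sqrt Z+|\HW|))$.

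There remains $f\sum_\mu\Theta(e_\mu;\pa_\mu P)$. The normal derivatives of $P$ vanish. For $a\in\{0,1\}$,
\[
\pa_aP=\sum_{b=0,1}(e_b\otimes \mathrm{II}_{ab}+\mathrm{II}_{ab}\otimes e_b)+O(R),
\]
where $\mathrm{II}$ is the second fundamental form of $S$. Polarizing the definition of $\Theta$ gives
\[
\sum_\mu\Theta(e_\mu;\pa_\mu P)=\tau(\mathbf H)-\sum_{a,b,k}\la e_a,J_ke_b\ra\alpha_k(\mathrm{II}_{ab})+O(\Gamma\sqrt Z+R\,\Gamma\sqrt E),
\]
with $\mathbf H=\mathrm{II}_{00}+\mathrm{II}_{11}$. The middle sum vanishes because $\mathrm{II}$ is symmetric. To $\tau(\mathbf H)$ we apply Lemma \ref{tau}, and we integrate $\pa_{\mathbf H}V$ by parts. As $|V|\le R^2\hE$, we conclude that
\begin{equation}\label{Zoff}
\int fZ\le C\int f|\HW|\sqrt Z+C\int(f+|\na f|)\Big(R\hE^{1/2}(\sqrt Z+|\HW|)+R^2\hE\Big).
\end{equation}

\emph{Step 2.} Given the solution $u=u_0+\tilde u$ and a small $\ep$, let $u_\ep=u_0+w_\ep\tilde u$. It equals $u$ for $R\ge\ep$ and $u_0$ for $R\le\ep/2$. By \eqref{ref}, Definition \ref{def} ii) and Lemma \ref{Dlemma}, near $S$ it satisfies
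\begin{equation}\label{near}
\sqrt Z+|\HW|\le C_uR^{-1}y^{-\nu},\qquad \hE\le CR^{-4}+C_uR^{-2}y^{-2\nu},
\end{equation}
uniformly in $\ep$. The same bounds hold for $u$. In particular $\int\eta|\HW(u_\ep)|^2\le C_u\ep^{1-2\nu}$.

Apply \eqref{Zoff} to $u_\ep$ with $f=\eta(1-w_r)w_{\ep'}$, where $\ep'<\ep/2$. This $f$ is admissible by dominated convergence in $t$. On the support of $\na w_{\ep'}$ we have $u_\ep=u_0$. By \eqref{ref}, that region contributes at most $C\int_{\ep'/2<R<\ep'}\eta R^{-3}\le C$, a constant independent of $u$. Absorb the factors $\sqrt Z$ multiplying $f$ into the left side. Then let $\ep'\to0$ and $\ep\to0$, using \eqref{near}.
\end{proof}

\section{A Monotonicity Formula}
By Lemma \ref{point} ii)--iv), $E-|\HW|^2$ is a divergence. Solutions are therefore critical points of $\int E$ for compactly supported variations.

On $R<r_1$ let $\xi=R\na R$, and define
\[
\sigma=\na_\xi\phi+\phi,\qquad \MK=|\iota_\xi F|^2+|\sigma|^2 .
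\]
Thus $\MK$ measures the failure of invariance under dilations normal to $S$. Let $p=\na\phi+\phi^\times dy$, a $1$-form on $M$. Then $E=|F|^2+|p|^2$ and $p(\xi)=\sigma-\rho$. Let $E^\perp$ be the part of $E$ coming from components orthogonal to $\xi$, so that
\begin{equation}\label{split}
R^2E=|\iota_\xi F|^2+|\sigma-\rho|^2+R^2E^\perp .
\end{equation}

\begin{lemma}\label{coerc}
On a solution, $C^{-1}R^2\hE\le\MK+U+R^2E^\perp\le CR^2\hE$.
\end{lemma}
\begin{proof}
The second inequality is immediate. For the first, let $Y=\MK+U+R^2E^\perp$, and note that $R^2|F|^2\le Y$. By \eqref{HW}, $|N|\le C|F|$. Let $v$ be the unit vector along the $\RR^4$-component of $\xi$. Equation \eqref{Fueter} expresses $\na_v\phi$ through $F_y$ and derivatives along the vectors $J_kv$, which are orthogonal to $\xi$. Hence $|p(\xi)|^2\le CY$. It follows that $|\rho|^2=|\sigma-p(\xi)|^2\le CY$ as well.
\end{proof}

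Write $\{f\}_r=\int_{R=r}\eta f$, and set
\[
\fe(r)=\{R^2\hE\}_r,\qquad \MH(r)=\{R^2E^\perp+U-\MK\}_r .
\]
Lemmas \ref{iso} and \ref{coerc} show that
\begin{equation}\label{Hbounds}
\MH+\{\MK\}_r\ge0,\qquad |\MH|\le C\fe,\qquad \fe\le C(\MH+2\{\MK\}_r).
\end{equation}
By \eqref{near}, $\limsup_{r\to0}\fe(r)\le C$, with a constant independent of $u$.

\begin{proposition}\label{mono}
For a Nahm pole solution, $\MH$ agrees almost everywhere on $(0,r_1)$ with a locally absolutely continuous function, and
\[
\MH'(r)=-\frac2r\{\MK\}_r+2r\{Z\}_r+O(\fe(r)).
\]
\end{proposition}
\begin{proof}
Consider the variation $\dot A=\iota_\xi F$, $\dot\phi=\sigma$. The $y$-component of $\xi$ is $y$, and its other components do not depend on $y$. This gives
\[
\dot F=\mathcal L_\xi F,\qquad \dot p=\mathcal L_\xi p+p,
\]
where $\mathcal L_\xi$ is the covariant Lie derivative. For the $dy$-component, the second formula reads $\dot N=\na_\xi N+2N$. The tensor $\na\xi$ is the identity on the three normal directions and is $O(R)$ on the tangent directions. Therefore
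\[
\dot E=\xi\cdot\na E+4E-2Z+O(RE),\qquad \dv\xi=3+O(R).
\]
On the other hand, the Euler--Lagrange equations give $\dot E=2\dv\Pi$, where $\Pi(v)=\la p(v),\sigma\ra+\la\iota_vF,\iota_\xi F\ra$. Hence
\[
\dv(E\xi-2\Pi)=-E+2Z+O(RE).
\]

We have $|\Pi|\le CR\hE$ and $\Pi(\xi)=\MK-\la\rho,\sigma\ra$. There is no flux through $y=0$, by Definition \ref{def} i). Thus the function $\mathcal P(r)=r^{-1}\{R^2E-2\MK+2\la\rho,\sigma\ra\}_r$ satisfies
\[
\mathcal P'=-\{E\}_r+2\{Z\}_r+O(\fe/r).
\]
The error includes the term coming from $\na\eta$.

Next, $y^2V$ depends only on $y\phi$, and $\na_\xi(y\phi)=y\sigma$. So $\xi\cdot\na V=\la\rho,\sigma\ra-2V$. Since $\dv(\xi/R)=2/R+O(1)$,
\[
\frac d{dr}\{V\}_r=\frac1r\{\la\rho,\sigma\ra\}_r+O(\fe).
\]
By \eqref{split} and \eqref{VU}, $\MH=r\mathcal P-2\{V\}_r$. Differentiating this gives the formula.
\end{proof}

\section{The A Priori Estimate}
\subsection{The Estimate Near $S$}
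Let $m(r)=\int_{r/2<R<r}\eta\hE$. Then $r\,m(r)$ is comparable to $\int_{r/2}^r\fe(s)\,ds/s$.

\begin{proposition}\label{inner}
There is $r_0\in(0,r_1]$, independent of the solution, with the following property. If $\sm=m(r_0)+m(r_0/2)$, then for $r\le r_0$,
\[
m(r)\le C(r^{-1}+\sm),\qquad I:=\int_{R<r_0/2}\eta Z\le C(1+\sm).
\]
Moreover $\int_0^{r_0/4}\{\MK\}_s\,ds/s\le C(1+\sm)$.
\end{proposition}
\begin{proof}
In this proof the constants are independent of $r_0$. Put
\[
B=\sup_{r\le r_0}\frac{r\,m(r)}{1+r\sm},\qquad B(r)=(1+r_0B)(1+r\sm).
\]
The number $B$ is finite by Definition \ref{def} and \eqref{near}. Sum over dyadic shells and use $r\log(2r_0/r)\le Cr_0$. This gives
\[
\int_0^r\fe\,ds+r^2\int_r^{r_0}\fe\,\frac{ds}{s^2}\le CB(r).
\]
Proposition \ref{tang} then gives $I\le C(1+r_0B)(1+\sm)$, so $rI\le CB(r)$.

Integrate Proposition \ref{mono} from $0$, where $|\MH|\le C$. For $r\le r_0/2$,
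\begin{equation}\label{up}
\MH(r)+2\int_0^r\{\MK\}_s\frac{ds}s\le C+2rI+C\int_0^r\fe\,ds\le CB(r).
\end{equation}

For a lower bound on $\MH$, combine Proposition \ref{mono} with the first inequality in \eqref{Hbounds}:
\[
(-\MH/r^2)'\ge-\frac2r\{Z\}_r-C\fe/r^2 .
\]
Choose $r'\in(r_0/4,r_0/2)$ with $\fe(r')\le Cr_0\sm$. Integrating from $r\le r_0/4$ to $r'$ gives
\[
-\MH(r)\le Cr\sm+2rI+Cr^2\int_r^{r_0}\fe\,\frac{ds}{s^2}\le CB(r).
\]
With \eqref{up}, this shows that $\int_0^r\{\MK\}_s\,ds/s\le CB(r)$ for $r\le r_0/4$.

The last inequality in \eqref{Hbounds} now gives $r\,m(r)\le CB(r)$ for $r\le r_0/4$. This also holds for $r_0/4\le r\le r_0$, since there $m(r)\le\sm+m(r_0/4)$. Thus $B\le C(1+r_0B)$. Choosing $r_0$ small gives $B\le C$, and all the claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Fix $r_0$ as above. From now on constants may depend on $r_0$ and $\Lambda$. Let $X(r)=\int_{R>r}\eta E$. By Proposition \ref{inner}, $\int_{R<r}\eta R^2\hE\le Cr(1+\sm)$. So for $r\le r_0/2$, Proposition \ref{outer} and the Cauchy--Schwarz inequality give
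\begin{equation}\label{close}
X(r)\le C+C\,m(r)^{1/2}\big(X(r/2)-X(r)\big)^{1/2}+Cr^{1/2}(1+\sm).
\end{equation}
Since $X(r/2)-X(r)\le m(r)$, a first consequence is
\begin{equation}\label{crude}
X(r)\le C(r^{-1}+\sm).
\end{equation}

Let $n\ge3$. Among the $n$ radii $r=2^{-j}r_0$ with $n\le j<2n$, there is one for which
\[
X(r/2)-X(r)\le X(4^{-n}r_0)/n\le C(4^n+\sm)/n .
\]
At this radius $m(r)\le C(4^n+\sm)$. Thus \eqref{close} gives
\[
X(r_0/8)\le X(r)\le C_n+Cn^{-1/2}\sm ,
\]
where $C$ does not depend on $n$. On the other hand, Lemma \ref{hardy} gives $\sm\le C X(r_0/8)$. Since $\sm$ is finite, choosing $n$ large yields
\[
\sm\le C .
\]

Now i) follows from \eqref{crude}, and iii) from Proposition \ref{inner}. For ii), use $\delta\le CD$, together with $\int_{R<r_0}\eta R^2\hE\le C$ near $S$ and Lemma \ref{hardy} elsewhere. \qed

\section{Compactness}
\subsection{The Interior}
\begin{proof}[Proof of Theorem \ref{thmB}]
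Write $\na$ for the full covariant derivative on $M$. The Euler--Lagrange equations of $\int E$ are the Yang--Mills--Higgs equations, and they imply
\[
\tfrac12\Delta|\phi|^2=|\na\phi|^2+2|\phi^\times|^2,\qquad |d_A^*F|\le C|\phi||\na\phi| .
\]
Thus $|\phi|^2$ is subharmonic. By Theorem \ref{thmA} ii), $|\phi|\le C$ on each compact subset of $M$. Integrating the first equation against a cutoff gives
\begin{equation}\label{morrey}
\int_{B_r}|\na\phi|^2\le Cr^3
\end{equation}
for small balls centred in that subset. These bounds are uniform under translation in $t$.

It suffices to bound $|F|$ on compact sets. Indeed, Uhlenbeck's Coulomb gauges \cite{Uhlenbeck} and elliptic regularity then give the higher estimates and the convergent subsequence. The integral bounds pass to the limit by Fatou's lemma.

Suppose that $|F|$ is unbounded on a compact set, for a sequence of solutions translated in $t$ if necessary. The usual point selection gives $X_n\to(x_*,y_*)$ with $y_*>0$, and $\lambda_n=|F_n(X_n)|^{-1/2}\to0$ with $|F_n|\le4\lambda_n^{-2}$ on $B_{\lambda_n}(X_n)$. Put $\Phi_n(r)=r^{-1}\int_{B_r(X_n)}|F_n|^2$. After rescaling by $\lambda_n$, the Higgs fields tend to zero uniformly. Elliptic estimates then give $\Phi_n(\lambda_n)\ge\ep_0$, where $\ep_0>0$ depends only on $G$.

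Price's identity \cite{Price} and \eqref{morrey} give
\[
\Phi_n'(r)\ge-Cr^{-1}\int_{B_r}|F_n||d_A^*F_n|\ge-Cr\,\Phi_n(r)^{1/2}.
\]
Hence $\Phi_n(r)\ge\frac34\ep_0$ for each small fixed $r$ and all large $n$.

We show that this concentration propagates along the whole vertical ray above $x_*$. Let $\chi_r(x)$ be a cutoff which equals $1$ for $|x-x_*|\le r$ and $0$ for $|x-x_*|\ge2r$. Define
\[
c_n(y)=-2\int_{\RR^4\times\{y\}}\chi_r\,\fp .
\]
We have $|F|^2=-2\fp+|F^+|^2+|F_y|^2$. By the equations, the last two terms are at most $C(|\na\phi|^2+|\phi|^4)$. Hence, by \eqref{morrey},
\[
\int_{y_*-r}^{y_*+r}c_n\,dy\ge\tfrac r2\,\Phi_n(r/2)-Cr^3\ge\ep_0r/4
\]
for small $r$ and large $n$. So $c_n\ge\ep_0/8$ at some height in this interval.

Fix $Y>2y_*$, and let $\mathcal A_r=\{r\le|x-x_*|\le2r,\ y_*/2\le y\le Y\}$. Covering $\mathcal A_r$ by balls, \eqref{morrey} gives $\int_{\mathcal A_r}|\na\phi_n|^2\le C_Yr^2$. Since $\pa_y\fp\,\mathrm{vol}=d\la F_y\we F\ra$ and $|F_y|\le C|\na\phi|$,
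\[
\int_{y_*/2}^Y|c_n'|\,dy\le\frac Cr\int_{\mathcal A_r}|\na\phi_n||F_n|\le C_Y\Big(\int_{\mathcal A_r}|F_n|^2\Big)^{1/2}.
\]
Pass to a subsequence along which the measures $|F_n|^2$ converge weakly to a Radon measure $\mu$. The sets $\mathcal A_{4^{-j}}$ are disjoint, so $\mu(\mathcal A_{4^{-j}})\to0$. For $r=4^{-j}$ small and then $n$ large, it follows that $c_n\ge\ep_0/16$ on all of $[y_*/2,Y]$.

Since $-2\fp\le|F|^2$, this gives
\[
\int_{|x-x_*|<1,\ y>y_*/2}|F_n|^2\ge\frac{\ep_0}{16}\Big(Y-\frac{y_*}2\Big).
\]
For large $Y$ this contradicts Theorem \ref{thmA} i).
\end{proof}

\subsection{The Knot Singularity}
Now let $G=\mathrm{SO}(3)$, with all weights equal to one. For $x\in S$ and $r<r_0$, let $\Sigma$ be the hemisphere $R=r$ in the normal half-space at $x$. Let $E_\Sigma$ be the part of $E$ coming from components tangent to $\Sigma$. Define the scale-invariant quantities
\[
L(x,r)=\int_\Sigma(U+R^2E_\Sigma),\qquad \varepsilon(x,r)=\int_\Sigma(\MK+R^2Z).
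\]
The proof of the next lemma classifies dilation-invariant solutions by an ODE along meridians; compare \cite{Mikhaylov,TaubesR}.

\begin{lemma}\label{hemi}
The model solution of weight $k$ has $L=2\pi k(k+2)$. Consider a sequence of hemispheres in Nahm pole solutions, with $\varepsilon\to0$ and $L$ bounded. After passing to a subsequence, there is an odd $k\ge1$ such that $\liminf L\ge2\pi k(k+2)$. Moreover, the pointwise distance from $R\phi$ to the gauge orbit of $(f\ft_1,g\ft_2,g\ft_3)$ in \eqref{model} tends to zero in $L^2_{\mathrm{loc}}$ of the open unit hemisphere.
\end{lemma}
\begin{proof}
Rescale to the unit hemisphere and use an adapted frame. Since $0\le E^\perp-E_\Sigma\le Z$, Lemma \ref{coerc} bounds $\int_\Sigma(E+D^2)$. Hence $F$, $\phi$, $\phi^\times$ and $\na\phi$ are bounded in $L^2_{\mathrm{loc}}$. By \cite{Uhlenbeck}, the restrictions to $\Sigma$ subconverge weakly in $H^1_{\mathrm{loc}}$ after gauge transformations.

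Up to errors $O(\sqrt Z)$, the equations \eqref{HW} are the extended Bogomolny equations
\[
\na_2\phi_1=-F_y(e_3),\quad \na_3\phi_1=F_y(e_2),\quad N_1=F(e_2,e_3),\quad N_2=N_3=0,\quad(\na_2+i\na_3)\varphi=0,
\]
where $\varphi=\phi_2-i\phi_3$. Up to errors $O(\sqrt\MK)$, we may substitute $\iota_\xi F=0$ and $\na_\xi\phi=-\phi$. The limit therefore satisfies
\begin{equation}\label{sphere}
\begin{gathered}
\na_s\phi_1=-\cos s\,\phi_1^\times,\qquad\na_\theta\phi_1=0,\qquad \star F=\sin s\,\phi_1^\times-\phi_1,\\
\na_s(\cos s\,\phi_a)=-\phi_a^\times\ \ (a=2,3),\qquad -\sin s\,\na_s\varphi+\frac{i}{\cos s}\na_\theta\varphi=\cos s\,\varphi .
\end{gathered}
\end{equation}
The last equation is an elliptic Cauchy--Riemann equation on the open hemisphere, including the pole. Together with the first line, it shows that the limit is smooth in Coulomb gauge.

\emph{The meridians.} In the variable $\vartheta\in(0,\infty)$, the triple $T=(\phi_1,\cos s\,\phi_2,\cos s\,\phi_3)$ solves Nahm's equations $\na_\vartheta T=-T^\times$ on each meridian. These conserve the trace-free part of $\la T_i,T_j\ra$. As $\vartheta\to\infty$ this Gram matrix tends to $\mathrm{diag}(n^2,0,0)$, where $n$ is the value of $|\phi_1|$ at the pole. So in a parallel frame $T=(f\ft_1,\bar g\ft_2,\bar g\ft_3)$, with
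\[
f'=-\bar g^2=n^2-f^2 .
\]
By Fatou's lemma $\int_\Sigma\delta^2<\infty$, so $T$ is unbounded as $\vartheta\to0$ on almost every meridian. Therefore $f=n\coth n\vartheta$ and $\bar g=n/\sinh n\vartheta$, with the obvious meaning if $n=0$. The function $g=\bar g\cosh\vartheta=|\phi_2|$ is bounded at the pole, so $n\ge1$. Thus $\phi$ is pointwise conjugate to $(f\ft_1,g\ft_2,g\ft_3)$.

\emph{The weight.} Lift the holonomy around the circles of latitude to $\mathrm{SU}(2)$, starting from the identity at the pole. For the original solutions, this lift tends to $-1$ at the equator. On small hemispheres this follows from \eqref{model} and Definition \ref{def} ii). It persists on larger ones because $F\to0$ at the boundary. At latitude $s$ the lift differs from $-1$ by at most a constant times the integral of $|F|$ over the band below, which is $O(\sqrt s)$ uniformly. So the lift tends to $-1$ for the limit as well.

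Put $q=\sin s$ and $a=qf-1$. Then $f_q=-g^2$ and $(1-q^2)g_q=(q-f)g$. By \eqref{sphere}, $\phi_1/f$ is parallel and $\star F=-a_q\,\phi_1/f$. The total flux has absolute value $2\pi(n-1)$. Hence $k=n-1$ is an odd integer.

\emph{The value of $L$.} The same equations give
\[
E_\Sigma=(f-qg^2)^2+2\,\frac{1+q^2}{1-q^2}\,a^2g^2,\qquad U=q^2g^4+2(a^2-1)g^2+q^{-2}.
\]
Using the formulas for $f_q$ and $g_q$, one checks that
\[
E_\Sigma+U=\frac d{dq}\big(qf^2-q^{-1}-2qag^2\big).
\]
The expression in parentheses tends to $0$ as $q\to0$ and equals $n^2-1$ at $q=1$. The area form is $dq\,d\theta$, so $L=2\pi k(k+2)$. This computation applies to the model of any weight. Lower semicontinuity of $L$, whose integrand is nonnegative, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Since $L\geq0$, Lemma \ref{hemi} implies that for every $\ep>0$,
\begin{equation}\label{lower}
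L\ge6\pi-\ep-C_\ep\,\varepsilon .
\end{equation}
Let $\mathsf A=\int_S\eta$ and $\kappa(r)=\int_0^r\{\MK\}_s\,ds/s$. We know that $\sm\le C$, so $\kappa\le C$, $I\le C$ and $\int_0^r\fe\le Cr$ for $r\le r_0/4$.

The bounds of Definition \ref{def} ii) and the first assertion of Lemma \ref{hemi} give $\MH(r)\to6\pi\mathsf A$ as $r\to0$. By Proposition \ref{mono},
\begin{equation}\label{upper}
\MH(r)+2\kappa(r)\le6\pi\mathsf A+Cr .
\end{equation}
Let $\mathrm{av}_r$ denote the average over $s\in[r/2,r]$ with respect to $ds/s$, and put $\omega(r)=\kappa(r)-\kappa(r/2)+r$. The volume form on $R=s$ differs from the product one by a factor $1+O(s)$, and so does the weight $\eta$. Hence
\begin{equation}\label{avg}
\mathrm{av}_r\int_S\eta\,\varepsilon\le C\omega(r),\qquad \mathrm{av}_r\MH=\mathrm{av}_r\int_S\eta L+O(\omega(r)).
\end{equation}

Combining \eqref{lower}--\eqref{avg} gives $\kappa(r/2)\le C\ep+C_\ep\omega(r)$. Since $\kappa$ is increasing and bounded, some $r=2^{-j}$ with $n\le j<2n$ has $\omega(r)\le C/n$. Therefore $\kappa(4^{-n})\le C\ep+C_\ep/n$. This shows that $\kappa(r)\to0$ as $r\to0$, uniformly in the solution and in $t_0$.

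Returning to \eqref{lower}--\eqref{avg}, we obtain
\[
\mathrm{av}_r\int_S\eta\,\big(\varepsilon+|L-6\pi|\big)\to0
\]
with the same uniformity. So outside a set of pairs $(x,s)$ of small measure, $\varepsilon$ is small and $L<7\pi$. On these hemispheres only $k=1$ can occur in Lemma \ref{hemi}, so $R\delta_0$ is small in measure. This is the stated estimate. It passes to $C^\infty_{\mathrm{loc}}$ limits by Fatou's lemma.
\end{proof}

\subsection{Floer Trajectories and Closed Surfaces}
\begin{proof}[Proof of Corollary \ref{corD}]
If $S=\RR\times K$, the class of Nahm pole solutions and the energy $\ME=\int Q(e_0)$ are invariant under translation. Theorem \ref{thmB} applies, and the limit has $\int Q(e_0)\le\Lambda$. The limit also inherits the interior bounds, uniformly in $t$. Its translates by any $t_n\to\pm\infty$ therefore subconverge to a solution with $Q(e_0)=0$. This proves i).

If $S$ is closed, then $b_r=w_r$. Integrate $\dv(w_r\Xi)$ against a cutoff at $|(x,y)|\sim\ell$. The result is at most $C\int_{|(x,y)|\sim\ell}(E+D^2/\ell^2)$ in absolute value, and this tends to zero by hypothesis. Hence $\ME=0$, which proves ii).
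\end{proof}

\end{document}
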